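\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}

\title[Subconvexity for Spinor L-Functions]{Subconvexity for Spinor L-Functions of factorable level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove subconvex bounds in the level aspect for spinor $L$-functions of conductor $N^2$ attached to Siegel cusp forms of degree two, provided that the squarefree level $N$ has a divisor between $N^{1/6+\delta}$ and $N^{1/4-\delta}$. For smooth $N$ the convexity exponent $1/2$ drops to $12/25$. The method applies to standard $L$-functions on $\GL(n)$ for every even $n$.
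\end{abstract}

\maketitle

\section{Introduction}

Central values of spinor $L$-functions have mostly been studied on average. Blomer \cite{Bl} evaluated their harmonic second moment for Siegel cusp forms of large weight, Waibel \cite{Wa} did so for large prime level, and Blomer and Das \cite{BD} computed a mixed moment with the standard $L$-function. By B\"ocherer's relation, the moment in \cite{Wa} is in effect a fourth moment. It runs over about $N^3$ forms of conductor $N^2$, so even a sharp sixth moment would only recover the convexity bound $N^{1/2+\eps}$ for a single central value.

In this article we break the convexity bound for a positive proportion of all squarefree levels, including all smooth ones.

Let $N$ be squarefree and let $S_k^{(2)}(N)$ be the space of Siegel cusp forms of degree two and weight $k$ for the group $\Gamma_0^{(2)}(N)$ of matrices in $\operatorname{Sp}_4(\Z)$ whose lower left block is divisible by $N$. Assume that $F\in S_k^{(2)}(N)$ generates an irreducible automorphic representation $\pi_F$. We say that $F$ is of \emph{general type} if $\pi_F$ belongs to the class (G) of Arthur's classification \cite{Ar,GT,Sc}, so that it transfers to a cuspidal representation of $\GL_4(\A)$. This excludes lifts, whose $L$-functions are products of factors of degree at most two. We write $L(s,F)$ for the finite part of the spinor $L$-function, with central point $1/2$. Its conductor divides $N^2$, and it equals $N^2$ exactly when $\pi_{F,p}$ is of type IIIa, VIa or VIb for all $p\mid N$. This is the case for every newform of general type that has non-zero harmonic weight in \cite{Wa}.

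\begin{thm}\label{thm1}
Let $N=N_1N_2$ be squarefree, let $F\in S_k^{(2)}(N)$ be of general type and let $\chi$ be a primitive character of conductor $r$ (possibly $1$) coprime to $N$. Then
\begin{align}\label{eq:main}
L(1/2+it,F\times\chi)\ll_{k,t,\eps}(Nr)^{\eps}\left(N_1^{3/5}+N_1^{2/5}N_2^{4/5}r^{8/5}\right)
\end{align}
for $t\in\R$. In particular, if $N$ has a divisor in $[N^{1/6+\delta},N^{1/4-\delta}]$, then
\begin{align}\label{eq:sub}
L(1/2,F)\ll_{k,\eps}N^{\frac12-\frac{2\delta}{5}+\eps}.
\end{align}
\end{thm}

For fixed $0<\delta<1/24$, a positive proportion of the squarefree integers have such a divisor, even a prime one. Theorem \ref{thm1} is the case $n=4$ of a result in arbitrary even rank. Let $\St$ be the Steinberg representation of $\GL_2(\Q_p)$ and let $\times$ denote normalized induction.

\begin{thm}\label{thm2}
Let $n=2b$ and let $\pi$ be a unitary cuspidal representation of $\GL_n(\A)$ of conductor $C=M^bq$, where $M$ is squarefree and $(M,q)=1$. Assume that for all $p\mid M$
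\begin{align}\label{eq:type}
\pi_p\simeq\chi_1\St\times\dots\times\chi_b\St\quad\text{with unramified quasi-characters }\chi_i.
\end{align}
Then
\begin{align*}
|L(1/2,\pi)|^{2n+2}\ll_{\pi_\infty,\eps}C^{\eps}\left(M^{b^2}q^{n}+M^{b^2+b}\right).
\end{align*}
\end{thm}

Nothing is assumed at the primes dividing $q$, and $\pi$ need not be self-dual or tempered. The bound is subconvex for $C^{1/(n+2)+\delta}\le q\le C^{1/n-\delta}$. For $q\asymp C^{1/(n+1)}$ it reads
\begin{align*}
L(1/2,\pi)\ll C^{\frac14-\frac{1}{4(n+1)^2}+\eps}.
\end{align*}

Subconvexity in the level aspect is known for $\GL(2)$, and for $\GL(2)\times\GL(2)$ with one factor fixed \cite{DFI,MV}. In higher rank, Nelson \cite{Ne1,Ne2} treats the spectral aspect. Marshall \cite{Ma} and Hu and Nelson \cite{HN} treat unitary groups with ramification of large, respectively even, depth, which excludes components such as \eqref{eq:type}. Mitra \cite{Mi} bounds certain symmetric square $L$-functions of conductor $p^3$, and Hou \cite{Ho} studies character twists on $\GL(4)$ in a hybrid range. To our knowledge, the only previous improvement on convexity for $L(1/2,F)$ in the situation of \eqref{eq:sub} is the logarithmic saving of weak subconvexity \cite{So,ST}.

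We write $L(1/2,\pi)^{n+1}$ as the period of a cusp form in $\pi$ against an Eisenstein series on $\GL(n+1)$. The Eisenstein series comes from an everywhere unramified representation, but we are free to choose ramified vectors in it. At $p\mid M$ we construct a vector that is fixed by a parahoric subgroup of index about $p^{b^2+b}$, and whose local zeta integral has square of size $p^{-b^2}$. At $p\mid q$ we take a unipotent translate of the spherical vector. Each choice alone gives less than convexity, and the saving comes from combining them.

The period then runs over an orbit of volume $M^{b^2}q^n$ in a space of volume $M^{b^2+b}$, and we have to show that this orbit does not accumulate anywhere. This is a counting problem for a bilinear equation in few variables with very large coefficients. After an average over the centre of $\GL_n(\Z/q\Z)$ it reduces to the divisor bound. The part of the orbit near the cusps is handled by Rankin--Selberg theory. No amplifier is used.

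The use of periods and translates follows Venkatesh \cite{Ve} and Michel and Venkatesh \cite{MV}. Bounding a period of this shape by a count on the larger group is the method of \cite{Ma,Ne1,Ne2}, and the centre of the smaller group also plays a key role in \cite{Ne1}. The test vector at $q$ is due to Nelson \cite[Question 2]{FP}, following \cite{BKL}. Theorem \ref{thm2} resembles the hybrid bounds for two forms of coprime levels in \cite{HM,KMS} and especially \cite{Kh}. In our case both levels belong to the same form, and one of them is moved to the Eisenstein series by the choice of vector.

Choosing $N_2$ close to $N^{1/5}$ gives the strongest form of Theorem \ref{thm1}:

\begin{kor}\label{kor1}
Let $0<\delta\le1/2$. If $N$ is squarefree with no prime factor larger than $N^{\delta}$, then every $F\in S_k^{(2)}(N)$ of general type satisfies
\begin{align*}
L(1/2,F)\ll_{k,\eps}N^{\frac{12}{25}+\frac{6\delta}{25}+\eps}.
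\end{align*}
\end{kor}

For prime $N$ and fixed $\chi$ our bound is not subconvex, and this case remains open. For prime level we obtain a hybrid result:

\begin{kor}\label{kor2}
Let $N$ be prime and let $F$ and $\chi$ be as in Theorem \ref{thm1}. If $N^{1/10+\delta}\le r\le N^{1/6-\delta}$, then
\begin{align*}
L(1/2,F\times\chi)\ll_{k,\eps}(N^2r^4)^{1/4}N^{-3\delta/5+\eps}.
\end{align*}
\end{kor}

\textit{Notation and conventions.} Throughout, $\A$ is the adele ring of $\Q$, $n=2b$, $m=n+1$, $G=\GL_m$ and $H=\GL_n$. We embed $\GL_{d-1}$ in $\GL_d$ as the upper left block. For a column vector $y$ of length $n$ let $u(y)=\left(\begin{smallmatrix}I_n&y\\0&1\end{smallmatrix}\right)$, and let $P$ be the group generated by $H$ and the $u(y)$. We write $U_d\subset\GL_d$ for the upper triangular unipotent group, $w_d$ for the antidiagonal permutation matrix, $e_d$ for the row vector $(0,\dots,0,1)$ of length $d$, and $g^\iota=(g^{T})^{-1}$. The standard character $\psi$ of $\Q\backslash\A$ defines a character of $U_d$ in the usual way. The $p$-adic valuation is $v$. The groups $\Z_p$, $U_d(\Z_p)$ and $K_d=\GL_d(\Z_p)$ have volume one. The value of $\eps$ may change from line to line. Implied constants may depend on $n$, $\pi_\infty$ and $\eps$, but never on $p$. A product of bounded factors over $p\mid C$ is therefore $\ll C^\eps$.

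\section{Whittaker Models and Local Zeta Integrals}

In this section and the next, all groups are taken over $\Q_p$. Let $\tau$ be an irreducible generic unitary representation of $\GL_d$ with Whittaker model $\W(\tau,\psi)$. A function $W\in\W(\tau,\psi)$ is determined by its restriction to $\GL_{d-1}$, and every smooth $\psi$-equivariant function with compact support modulo $U_{d-1}$ is such a restriction \cite{BZ,Co}. The norm
\begin{align*}
\|W\|^2=\int_{U_{d-1}\backslash\GL_{d-1}}|W(h)|^2\,dh
\end{align*}
is $\GL_d$-invariant \cite{Be}. Put $\wt W(g)=W(w_dg^\iota)$, so that $\wt W\in\W(\wt\tau,\bar\psi)$. The map sending $W$ to the complex conjugate of $\wt W$ is an involution of $\W(\tau,\psi)$, and by Schur's lemma it multiplies norms by a constant. Hence $\|\wt W\|=\|W\|$.

If $W$ is right invariant under a subgroup $J$, then
\begin{align}\label{eq:supp}
W(g)\neq0\quad\Longrightarrow\quad\psi\text{ is trivial on }U_d\cap gJg^{-1}.
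\end{align}
In particular, a spherical $W$ is supported on the cosets $U_d\diag(p^{\lambda_1},\dots,p^{\lambda_d})K_d$ with $\lambda_1\ge\dots\ge\lambda_d$. Its restriction to $\GL_{d-1}$ is supported on $v(\det h)\ge0$, and the part of the support with $v(\det h)=0$ is $U_{d-1}K_{d-1}$.

If $\tau$ has conductor $p^c$, its newvector $W^\circ$ is invariant under
\[K_1(p^c)=\{k\in K_d\mid e_dk\equiv e_d\ (\operatorname{mod}p^c)\},\]
and we normalize it by $W^\circ(1)=1$. Write $L(s,\tau)=\prod_i(1-\alpha_ip^{-s})^{-1}$. The formula of Shintani and Miyauchi \cite[Theorem 4.1]{Miy} and Cauchy's identity give
\begin{align}\label{eq:new}
1\le\|W^\circ\|^2\le\prod_{i,j}(1-\alpha_i\bar\alpha_jp^{-1})^{-1}.
\end{align}
The exponents of a local component of a unitary cuspidal representation of $\GL_n(\A)$ are at most $1/2-1/(n^2+1)$ in absolute value \cite{LRS,MS}. For such a component, and for tempered $\tau$, the right hand side of \eqref{eq:new} is therefore bounded.

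Let $W'\in\W(\tau',\bar\psi)$ for an irreducible generic unitary representation $\tau'$ of $H$. According as $\tau$ is a representation of $G$ or of $H$, we set
\begin{align*}
Z(s,W,W')&=\int_{U_n\backslash H}W(h)W'(h)|\det h|^{s-1/2}\,dh,\\
\Psi(s,W,W',\Phi)&=\int_{U_n\backslash H}W(h)W'(h)\Phi(e_nh)|\det h|^{s}\,dh,
\end{align*}
where $\Phi$ is a Schwartz function on $\Q_p^n$. Let $I(s)$ be either integral, and let $\wt I(s)$ be the same integral formed with $\wt W$, $\wt W'$ and the Fourier transform $\widehat\Phi$. By \cite{JPSS}, $I(s)/L(s,\tau\times\tau')$ is a Laurent polynomial in $p^{-s}$ and
\begin{align}\label{eq:fe}
\frac{\wt I(1-s)}{L(1-s,\wt\tau\times\wt\tau')}=\pm\,\varepsilon(1/2,\tau\times\tau',\psi)\,p^{\nu(1/2-s)}\frac{I(s)}{L(s,\tau\times\tau')}.
\end{align}
Here $p^\nu$ is the conductor of the pair, the root number has absolute value one, and the sign is $+$ if both central characters are unramified. The Iwasawa decomposition and the invariance of the norm show that
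\begin{align}\label{eq:psi1}
\Psi(1,\overline{W'},W',\Phi)=(1-p^{-n})^{-1}\|W'\|^2\int_{\Q_p^n}\Phi(y)\,dy.
\end{align}

We will evaluate all ramified integrals by looking at supports. Write $I(s)=\sum_jI_jp^{j(1/2-s)}$, where the $j$-th term is the contribution of $v(\det h)=j$, and define $\wt I_j$ likewise.

\begin{lemma}\label{mono}
Assume that $I_j=0$ for $j<0$ and $\wt I_j=0$ for $j<-\nu$. Then $I(s)=I_0\,L(s,\tau\times\tau')$ and $|I_0|=|\wt I_{-\nu}|$.
\end{lemma}

\begin{proof}
Put $x=p^{1/2-s}$. The right hand side of \eqref{eq:fe} contains only powers $x^j$ with $j\ge\nu$, and the left hand side only powers with $j\le\nu$. So both are multiples of $x^\nu$, and we compare coefficients.
\end{proof}

\section{Test Vectors}

Let $\mathfrak a=\{\mu\in(i\R)^m\mid\sum_j\mu_j=0\}$. For $\mu\in\mathfrak a$, the representation $\sigma_\mu=|\cdot|^{\mu_1}\times\dots\times|\cdot|^{\mu_m}$ of $G$ is irreducible and tempered and has trivial central character. We identify it with its Whittaker model by sending the spherical vector with value $1$ at the identity to $W_\mu^\circ$. A family $W_\mu\in\W(\sigma_\mu,\psi)$ is called \emph{continuous} if the corresponding functions on $K_m$ depend continuously on $\mu$. In this section $\pi_p$ is a local component of a unitary cuspidal representation of $H(\A)$.

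\begin{lemma}\label{para}
Let $p$ be sufficiently large in terms of $n$, and let $\pi_p$ be as in \eqref{eq:type}. Put $a_i=(i-m)/2$ for $1\le i\le m$, and let $J$ be the unit group of the order
\begin{align}\label{eq:order}
\{x\in\operatorname{Mat}_m(\Q_p)\mid v(x_{ij})\ge a_i-a_j\}.
\end{align}
There are a unit vector $W'\in\W(\pi_p,\bar\psi)$, a continuous family of $J$-invariant vectors $W_\mu$ with $\|W_\mu\|\ll1$, and a constant $\kappa_p$ independent of $s$ and $\mu$, such that
\begin{align*}
Z(s,W_\mu,W')=\kappa_pL(s,\sigma_\mu\times\pi_p),\qquad|\kappa_p|^2\gg p^{-b^2}.
\end{align*}
The vector $W'$ is invariant under $J_H=J\cap H$, and $W_\mu|_H$ is supported on $v(\det h)\ge0$.
\end{lemma}

The groups $J$ and $J_H$ are parahoric of type $(b+1,b)$ and $(b,b)$, so that
\begin{align}\label{eq:vol}
\vol(J)\asymp p^{-b^2-b},\qquad\vol(J_H)\asymp p^{-b^2}.
\end{align}

\begin{proof}
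\emph{Step 1: The zeta integral.} For $c\in(\frac12\Z)^d$ let $J(c)$ be defined like $J$, with $c$ in place of $a$. Then $J(c)^\iota=J(-c)$. A monomial matrix $w$ acts on such vectors by $(wc)_i=c_j+v(w_{ij})$, where $w_{ij}\ne0$. We have $wJ(c)w^{-1}=J(wc)$, and $w\in J(c)$ if $wc=c$. By \eqref{eq:supp}, a $J(c)$-invariant Whittaker function vanishes at $w$ unless
\begin{align}\label{eq:dom}
(wc)_i\ge(wc)_{i+1}-1/2\quad\text{for all }i.
\end{align}

Put $a'=(a_1,\dots,a_n)$, so that $J_H=J(a')$, and put $\omega=\vol(U_n\backslash U_nJ_H)$. The group $H$ is the union of the sets $U_nwJ_H$ with $w$ monomial, and the same holds with $J_H^\iota$ in place of $J_H$. Let $W\in\W(\sigma_\mu,\psi)$ be $J$-invariant and let $w\in H$ be monomial. Then $(wa)_m=0$. If $W(w)\ne0$, then \eqref{eq:dom} gives $(wa)_i\ge a_i$ for all $i$. Hence $v(\det w)\ge0$, with equality only for $w\in J_H$. If $\wt W(w)\ne0$, we get in the same way $(w(-a))_i\ge a_i$, and so $v(\det w)\ge2\sum_ia_i=-bm$. The pair $\sigma_\mu\times\pi_p$ has conductor $p^{bm}$. Lemma \ref{mono} therefore shows that
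\begin{align}\label{eq:Z}
Z(s,W,W')=\omega\,W(1)W'(1)\,L(s,\sigma_\mu\times\pi_p)
\end{align}
for all $J$-invariant $W$ and all $J_H$-invariant $W'$.

\emph{Step 2: The vector $W'$.} The intersection of $J_H$ with the standard parabolic subgroup $Q$ of type $(2,\dots,2)$ projects onto a product of Iwahori subgroups of $\GL_2$. So a representation of the form \eqref{eq:type} has a $J_H$-invariant vector supported on $QJ_H$. Let $W'$ be its Whittaker function, scaled to have norm one.

Let $\Phi$ be the characteristic function of $\{y\mid v(y_j)\ge a_n-a_j\}$. This lattice is stable under $J_H$ and has volume $p^{-b^2}$, and $\widehat\Phi$ is supported on $\{y\mid v(y_j)\ge a_j\}$. Consider $\Psi(s,\overline{W'},W',\Phi)$. If $\Phi(e_nw)\ne0$, then $(wa')_n\ge a_n$. By \eqref{eq:dom} the integrand is supported on $v(\det w)\ge0$, with equality only for $w\in J_H$. If $\widehat\Phi(e_nw)\ne0$, then $(w(-a'))_n\ge0$. By \eqref{eq:dom} the dual integrand is supported on
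\[v(\det w)\ge-\frac{n(n-1)}4-\frac{n(n+1)}4=-2b^2.\]
Since the pair $\St\times\St$ has conductor $p^2$, the pair $\wt\pi_p\times\pi_p$ has conductor $p^{2b^2}$. By Lemma \ref{mono} the integral equals $\omega|W'(1)|^2L(s,\wt\pi_p\times\pi_p)$. The bound for the exponents gives $L(1,\wt\pi_p\times\pi_p)\ll1$, and \eqref{eq:psi1} yields
\begin{align}\label{eq:lower}
\omega|W'(1)|^2\gg p^{-b^2}.
\end{align}
Moreover, let $W''$ be a $J_H$-invariant unit vector in the Whittaker model of any generic unitary representation of $H$. Keeping only the contribution of $U_nJ_H$ in \eqref{eq:psi1}, we find
\begin{align}\label{eq:upper}
\omega|W''(1)|^2\ll p^{-b^2}.
\end{align}

\emph{Step 3: Two nearby vectors.} Let $\xi$ be the function on $H$ that is supported on $U_nJ_H$ and given there by $\xi(uk)=\psi(u)$. Put $t=\diag(p^{2a_1},\dots,p^{2a_n})\in H$, so that $tJ^\iota t^{-1}=J$. Define $W_0,W_1\in\W(\sigma_\mu,\psi)$ by
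\begin{align*}
W_0(h)=\xi(h),\qquad\wt W_1(h)=\overline{\xi(ht^{-1})}\qquad(h\in H).
\end{align*}
Then $\|W_0\|^2=\omega$. We have $W_0(hu(y))=\psi(e_nhy)\xi(h)$, and $e_nhy\in\Z_p$ for $h\in U_nJ_H$ and $u(y)\in J$. Hence $W_0$ is invariant under $J\cap P$. Likewise $\wt W_1$ is invariant under $J^\iota\cap P$, so $W_1$ is invariant under $J\cap P^\iota$. We claim that
\begin{align}\label{eq:close}
\|W_0-W_1\|^2\ll\omega/p.
\end{align}

Let $d\tau$ be the Plancherel measure on the tempered dual of $H$. The Whittaker--Plancherel formula \cite[\S2.14]{BP}, applied to the restriction of $\wt W_0-\wt W_1$ to $H$, gives
\begin{align}\label{eq:planch}
\|W_0-W_1\|^2\asymp\int\sum_{W''}\left|Z(1/2,\wt W_0,\wt W'')-Z(1/2,\wt W_1,\wt W'')\right|^2d\tau.
\end{align}
Here $W''$ runs over an orthonormal basis of $\W(\tau,\bar\psi)^{J_H}$, which has at most $n!$ elements, and the constants only reflect our normalization of measures.

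Let $\Pi\in H$ be block diagonal with $b$ blocks $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. It adds $1/2$ to each entry of $a'$, so it normalizes $J_H$. The matrix $w_nt^{-1}$ adds $m/2$ to each entry of $a'$, so it lies in $\Pi^mJ_H$. By \eqref{eq:fe} and the definitions,
\begin{align*}
Z(1/2,\wt W_0,\wt W'')&=\gamma(1/2,\sigma_\mu\times\tau,\psi)\,\omega W''(1),\\
Z(1/2,\wt W_1,\wt W'')&=\omega\wt W''(t)=\omega W''(\Pi^m).
\end{align*}
The $\gamma$-factor has absolute value one. By \eqref{eq:upper}, the integrand in \eqref{eq:planch} is $\ll\omega p^{-b^2}$.

A tempered $\tau$ with $\tau^{J_H}\ne0$ is induced from unramified unitary twists of Steinberg representations of groups $\GL_{d_i}$. Iwahori subgroups are the only parahoric subgroups that fix a vector in a Steinberg representation. Mackey's formula therefore shows that all $d_i\le2$, and that one of two cases occurs.

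In the first case some $d_i$ equals $1$. Then $\tau$ also has a vector fixed by a parahoric subgroup of type $(b+1,b-1)$. The Plancherel measure of these $\tau$ is at most the reciprocal of the volume of that subgroup, which is $\ll p^{b^2-1}$. They contribute $\ll\omega/p$.

In the second case $\tau$ is of the form \eqref{eq:type} with unitary $\chi_i$, and $\tau^{J_H}$ is spanned by the vector from Step 2. The matrix $\Pi$ lies in the Levi factor of $Q$ and acts on this vector by the product $\alpha=\prod_i(-\chi_i(p))$ of the Atkin--Lehner eigenvalues. On the other hand, $\varepsilon(1/2,\sigma_\mu\times\tau,\psi)=\alpha^m$, and
\[L(1/2,\sigma_\mu\times\tau)=\prod_{i,j}(1-\chi_i(p)p^{-1-\mu_j})^{-1}=1+\mathcal O(1/p).\]
So the $\gamma$-factor is $\alpha^m(1+\mathcal O(1/p))$, and the integrand is $\ll\omega p^{-b^2-2}$. These $\tau$ have measure at most $\vol(J_H)^{-1}\ll p^{b^2}$. This proves \eqref{eq:close}.

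\emph{Step 4: The vector $W_\mu$.} We have
\begin{align}\label{eq:gen}
J=\Z_p^\times(J\cap P)(J\cap P^\iota)(J\cap P).
\end{align}
Indeed, $k\in J$ is invertible modulo the radical of \eqref{eq:order}, so $v(k_{mj})=-a_j$ for some $j$. After multiplying on the right by a suitable $u(y)\in J$ and by a scalar, we may assume that $k_{mm}=1$. The matrix $k'$ obtained from the identity by replacing its last row with $e_mk$ then lies in $J\cap P^\iota$, and $kk'^{-1}\in J\cap P$.

By \eqref{eq:close} and \eqref{eq:gen}, every element of $J$ moves $W_0$ by $\mathcal O((\omega/p)^{1/2})$. Let $W$ be the average of $W_0$ over $J$. Then $\|W\|^2\le\omega$ and
\[\omega W(1)=\langle W,W_0\rangle=\omega(1+\mathcal O(p^{-1/2})).\]
For large $p$ we can therefore put $W_\mu=\omega^{-1/2}W/W(1)$, and $\|W_\mu\|\ll1$. This is the shortest $J$-invariant vector with $W_\mu(1)=\omega^{-1/2}$. Since the Whittaker functional is continuous in $\mu$, so is $W_\mu$. The lemma now follows from \eqref{eq:Z} and \eqref{eq:lower} with $\kappa_p=\omega^{1/2}W'(1)$.
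\end{proof}

The next lemma is a quantitative version, for unramified representations of $G$, of Nelson's test vector in \cite[Question 2]{FP}.

\begin{lemma}\label{trans}
Let $\pi_p$ have conductor $p^c>1$, let $v(q)=c$ and put $\beta=q^{-1}e_n^T$. Let $W_\mu(g)=W_\mu^\circ(gu(\beta))$. There are a unit vector $W'\in\W(\pi_p,\bar\psi)$, invariant under $K_1(p^c)^\iota$, and a constant $\kappa_p$ independent of $s$ and $\mu$, such that
\begin{align*}
Z(s,W_\mu,W')=\kappa_pL(s,\sigma_\mu\times\pi_p),\qquad|\kappa_p|^2\gg p^{-cn}.
\end{align*}
\end{lemma}

\begin{proof}
Choose $W'$ such that $\wt W'$ is the newvector of $\wt\pi_p$. By \eqref{eq:new} we have $\|W'\|\asymp1$, so we may normalize at the end. For $h\in H$ we have $W_\mu(h)=\psi(e_nh\beta)W_\mu^\circ(h)$, which vanishes for $v(\det h)<0$. Further, $\wt W_\mu(h)=\wt W_\mu^\circ(hu(\beta)^\iota)$. The last row of $hu(\beta)^\iota$ has norm $p^c$, so its Iwasawa coordinates satisfy $\lambda_m=-c$. Hence $\wt W_\mu(h)=0$ for $v(\det h)<-cm$. Lemma \ref{mono} gives the stated formula with
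\begin{align*}
\kappa_p=\int_{K_n}W'(k)\psi(e_nk\beta)\,dk.
\end{align*}

Let $W^\circ$ be the spherical vector of any unramified tempered representation of $H$, and put $\Phi(y)=1_{\Z_p^n}(y)\psi(y\beta)$. For $I(s)=\Psi(s,W^\circ,W',\Phi)$ we have $I_j=0$ for $j<0$ and $I_0=\kappa_p$. The function $\widehat\Phi$ is the characteristic function of $\pm q^{-1}e_n+\Z_p^n$. So the dual integral runs over $h=\pm q^{-1}h_1k$ with $h_1\in\GL_{n-1}$ and $k\in K_1(p^c)$. By the support of $\wt W^\circ$ we have $\wt I_j=0$ for $j<-cn$, and only $\pm q^{-1}U_nK_1(p^c)$ contributes to $\wt I_{-cn}$. A second application of Lemma \ref{mono} gives
\[|\kappa_p|=p^{cn/2}\vol(K_1(p^c))\ge p^{-cn/2}.\qedhere\]
\end{proof}

At one auxiliary prime we use a vector that removes the degenerate terms from the Fourier expansion of the Eisenstein series. We choose it so that the functional equation is preserved.

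\begin{lemma}\label{aux}
There is a continuous family $W_\mu$ with $\|W_\mu\|\ll p^{\mathcal O(1)}$, invariant under the principal congruence subgroup of level $p^{2m}$, such that $W_\mu|_H$ has compact support modulo $U_n$ and
\begin{align}\label{eq:aux}
Z(s,W_\mu,W^\circ)=L(1-s,\wt\sigma_\mu\times\wt\tau)^{-1}
\end{align}
for the spherical vector $W^\circ$ of every unramified generic unitary representation $\tau$ of $H$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be the Satake parameters of $\tau$. We have $Z(s,W_\mu^\circ,W^\circ)=L(s,\sigma_\mu\times\tau)$. By applying an element of the spherical Hecke algebra of $H$ to $W_\mu^\circ$, we can multiply this by any symmetric Laurent polynomial in the $\alpha_ip^{-s}$. Let $W_\mu$ be the vector obtained from
\[\prod_{i,j}(1-\alpha_ip^{-s-\mu_j})(1-\alpha_i^{-1}p^{s+\mu_j-1}).\]
Then \eqref{eq:aux} holds. The Hecke operator is continuous in $\mu$, has $L^1$-norm $\ll p^{\mathcal O(1)}$, and is supported on matrices $x$ for which $p^mx$ and $p^mx^{-1}$ are integral. This gives the norm and the level. Finally, the values $W_\mu(\diag(p^{\lambda_1},\dots,p^{\lambda_n}))$ are, up to non-zero factors, the coefficients in the expansion of \eqref{eq:aux} in Schur functions. Since \eqref{eq:aux} is a Laurent polynomial, almost all of them vanish.
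\end{proof}

\section{Eisenstein Series and the Global Period}

Let $\pi$ be as in Theorem \ref{thm2}. Moving the small prime factors of $M$ into $q$ changes the asserted bound by a constant, so we may assume that Lemma \ref{para} applies to all $p\mid M$. We put
\begin{align}\label{eq:VD}
V=M^{b^2}q^n,\qquad\Delta=M^{b^2+b},\qquad\text{so that}\quad C^m=qV\Delta.
\end{align}
Let $\ell\ll\log2C$ be the least prime not dividing $C$. We choose $W_{\mu,p}$ and $W'_p$ by Lemma \ref{para} for $p\mid M$ and by Lemma \ref{trans} for $p\mid q$, and we choose $W_{\mu,\ell}$ by Lemma \ref{aux}. All other vectors at finite places are the normalized spherical ones.

The vector $W_{\mu,p}$ is invariant under a group $J_p\supset\Z_p^\times$. It is the group $J$ of Lemma \ref{para} for $p\mid M$, the group $u(\beta)K_mu(-\beta)$ for $p\mid q$, the product of $\Z_\ell^\times$ and the principal congruence subgroup of level $\ell^{2m}$ for $p=\ell$, and $K_m$ otherwise. For $p\mid q$ we have $J_p\cap H=K_1(p^{v(q)})^\iota$. From now on $J=\prod_pJ_p$. By \eqref{eq:vol} and Lemmas \ref{para} and \ref{trans}, the group $J$ and the number $\kappa=\prod_{p\mid C}\kappa_p$ satisfy
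\begin{align}\label{eq:sizes}
\vol(J)\gg C^{-\eps}\Delta^{-1},\qquad\vol(J\cap H)\ll C^\eps V^{-1},\qquad|\kappa|^2\gg C^{-\eps}V^{-1}.
\end{align}

At the real place, let $W^\circ_{\mu,\infty}$ be the Jacquet integral of the spherical vector with value $1$ at the identity. Put $W_{\mu,\infty}=\sigma_\mu(f)W^\circ_{\mu,\infty}$ with $f\in C_c^\infty(\SL_m(\R))$, and let $W'_\infty\in\W(\pi_\infty,\bar\psi)$. The exponents of $\pi_\infty$ are less than $1/2$. By the standard estimates for Whittaker functions \cite{Ja}, the integral $Z(s,W_{\mu,\infty},W'_\infty)$ converges absolutely for $\Re s\ge1/2$ and $\mu$ in a complex neighbourhood of $0$. There it is holomorphic in $\mu$ and bounded in vertical strips. For $\mu=0$, the bilinear form $Z(1/2,\cdot,\cdot)$ is continuous and non-zero \cite{Ja}, and the vectors $\sigma_0(f)W^\circ_{0,\infty}$ are dense because $\sigma_0$ is irreducible and $m$ is odd. So we can fix $f$ and $W'_\infty$, depending only on $\pi_\infty$, with
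\begin{align}\label{eq:arch}
Z(1/2,W_{0,\infty},W'_\infty)\ne0.
\end{align}

Let $\phi'\in\pi$ be the cusp form with Whittaker function $W'=W'_\infty\prod_pW'_p$. For regular $\mu\in\mathfrak a$, form the Borel Eisenstein series on $G(\A)$ attached to the vector with components $W^\circ_{\mu,\infty}$ and $W_{\mu,p}$, and let $E_\mu$ be its product with $\prod_{i<j}\zeta(1+\mu_i-\mu_j)$. By the Casselman--Shalika formula, $E_\mu$ has Whittaker function $W^\circ_{\mu,\infty}\prod_pW_{\mu,p}$.

Fix a small ball near $0$ whose closure lies in an open Weyl chamber of $\mathfrak a$, and fix a large integer $D$. Monomials are linearly independent on the ball. So there is a smooth function $\vartheta_0$ supported on it with $\int\vartheta_0(\mu)R(\mu)\,d\mu=R(0)$ for all polynomials $R$ of degree less than $D$. With $Y=C^\eps$ we set
\begin{align*}
\vartheta(\mu)=Y^n\vartheta_0(Y\mu),\qquad\phi_0=\int_{\mathfrak a}\vartheta(\mu)E_\mu\,d\mu,\qquad\phi(g)=\int_{\SL_m(\R)}f(x)\phi_0(gx)\,dx.
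\end{align*}
The functions $\phi_0$ and $\phi$ are right $J$-invariant functions on $\bar G(\Q)\backslash\bar G(\A)$, where $\bar G=\operatorname{PGL}_m$. By Schur's lemma, the norm of $W_{\mu,p}$ in the induced model is $\|W_{\mu,p}\|/\|W^\circ_{\mu,p}\|$. On the support of $\vartheta$ each zeta factor is $\ll Y$. Langlands' formula for the norm of a wave packet \cite[Chapter VI]{MW} thus gives
\begin{align}\label{eq:L2}
\int_{\bar G(\Q)\backslash\bar G(\A)}|\phi_0(g)|^2\,dg\ll C^\eps.
\end{align}

The constant terms of $E_\mu$ along all proper standard parabolic subgroups vanish on $P(\A)G(\R)$. Indeed, as a function of the vector at $\ell$, such a constant term factors through a Jacquet module. The vectors with compact support on $U_n\backslash H(\Q_\ell)$ form a $P(\Q_\ell)$-module isomorphic to the restriction of a supercuspidal representation \cite{BZ}, so they map to zero in every proper Jacquet module. The proof of the Fourier expansion of a cusp form \cite{Co} uses only this vanishing on $P(\A)$. Hence
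\begin{align}\label{eq:fourier}
\phi_0(g)=\sum_{\gamma\in U_n(\Q)\backslash H(\Q)}W_{\phi_0}(\gamma g)\qquad\text{for }g\in P(\A)G(\R),
\end{align}
where $W_{\phi_0}$ is the Whittaker function of $\phi_0$. The same holds for $\phi$. Unfolding gives, for large $\Re s$,
\begin{align}\label{eq:period}
\int_{H(\Q)\backslash H(\A)}\phi(h)\phi'(h)|\det h|^{s-1/2}\,dh=\kappa\int_{\mathfrak a}\vartheta(\mu)\cZ_\mu(s)\,d\mu,
\end{align}
where
\begin{align*}
\cZ_\mu(s)=Z(s,W_{\mu,\infty},W'_\infty)\prod_{j=1}^m\frac{L(s+\mu_j,\pi)}{L(s+\mu_j,\pi_\ell)L(1-s-\mu_j,\wt\pi_\ell)}.
\end{align*}

We will cut this period into dyadic pieces. For $1\le X\le C^{m/2}$ put
\[H_X=\{h\in H(\A)\mid1/2\le X|\det h|\le4\},\qquad[H_X]=H(\Q)\backslash H_X.\]
Below, $\eta$ denotes a row vector and $y$ a column vector, and $\A_f$ is the ring of finite adeles.

\begin{lemma}\label{RS}
Let $\cB\subset\R^n$ be a fixed ball, and let $\Lambda\subset\A_f^n$ be a subgroup with $C^{A}\widehat\Z^n\subset\Lambda\subset C^{-A}\widehat\Z^n$ for a fixed integer $A$. Then
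\begin{align}\label{eq:row}
\int_{[H_X]}|\phi'(h)|^2\,\#\{0\ne\eta\in\Q^n\mid\eta h\in\cB\times\Lambda\}\,dh&\ll C^\eps X\vol(\Lambda),\\ \label{eq:col}
\int_{[H_X]}|\phi'(h)|^2\,\#\{0\ne y\in\Q^n\mid h^{-1}y\in\cB\times\Lambda\}\,dh&\ll C^\eps X^{-1}\vol(\Lambda),\\ \label{eq:mass}
\int_{[H_X]}|\phi'(h)|^2\,dh&\ll C^\eps.
\end{align}
Moreover, uniformly for $x$ in a fixed compact subset of $\SL_m(\R)$,
\begin{align}\label{eq:mir}
\int_{[H_X]}\int_{\Q^n\backslash\A^n}|\phi_0(u(y)hx)|^2\,dy\,dh\ll C^\eps.
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi=\Phi_\infty1_\Lambda$, where $\Phi_\infty\ge1_\cB$ is a Schwartz function. By Rankin--Selberg unfolding, the left hand side of \eqref{eq:row} is
\[\ll X^{1+\eps}\int_{U_n(\A)\backslash H(\A)}|W'(h)|^2\Phi(e_nh)|\det h|^{1+\eps}\,dh.\]
This integral is an Euler product. The real factor is a constant. The primes $p\nmid C$ contribute at most $L(1+\eps,\pi\times\wt\pi)$, which is $\ll C^\eps$ by \cite{Li}. For $p\mid C$, the vector $W'_p$ is invariant under a principal congruence subgroup of level $p^{\mathcal O(v(C))}$. By \eqref{eq:supp} we have $|\det h|_p\le p^{\mathcal O(v(C))}$ on the support of the local integrand. At the total cost of $C^\eps$ we may therefore replace $1+\eps$ by $1$ at these primes, and \eqref{eq:row} follows from \eqref{eq:psi1}.

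The same argument for the cusp form $\phi'(h^\iota)$, whose Whittaker function is $\wt W'$, gives \eqref{eq:col}. The integral in \eqref{eq:mass} does not depend on $X$, because $|\phi'|$ is invariant under the centre. For $X=1$, $\Lambda=\widehat\Z^n$ and large $\cB$, the count in \eqref{eq:row} is at least $1$ by Minkowski's theorem. This proves \eqref{eq:mass}.

By \eqref{eq:fourier}, the left hand side of \eqref{eq:mir} unfolds to the integral of $|W_{\phi_0}(hx)|^2$ over $U_n(\A)\backslash H_X$. Since $\int|\vartheta|\ll1$, it is
\[\ll X^\eps\sup_\mu\int_{U_n(\A)\backslash H(\A)}\Big|W^\circ_{\mu,\infty}(h_\infty x)\prod_pW_{\mu,p}(h_p)\Big|^2|\det h|^\eps\,dh.\]
The real factor is bounded, and the factor at $\ell$ is $\ll\ell^{\mathcal O(1)}$. The primes $p\nmid C\ell$ contribute at most $\zeta(1+\eps)^{m^2}$. For $p\mid C$ the integrand is supported on $|\det h|_p\le1$, so the local factor is at most $\|W_{\mu,p}\|^2\ll1$.
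\end{proof}

\section{Restriction Norms and a Counting Problem}

In this section we bound the restriction of $\phi$ to $[H_X]$ in two ways. The first uses the whole group $G$ and produces the saving. The second uses only $P$ and has the strength of the convexity bound; we need it on a small exceptional set.

Let $\Omega_\infty\subset\SL_m(\R)$ be a compact symmetric neighbourhood of the identity that contains the support of $f$. Let $\Omega$ be the image of $\Omega_\infty\times J$ in $\bar G(\A)$. For $h\in H_X$ put
\begin{align*}
w(h)=\#\{\gamma\in H(\Q)\backslash\bar G(\Q)\mid\gamma h\in H_X\Omega^2\}.
\end{align*}
This is a function on $[H_X]$ with $w\ge1$. It counts the sheets of the orbit that pass near $h$.

\begin{lemma}\label{bulk}
We have
\[\int_{[H_X]}\frac{|\phi(h)|^2}{w(h)}\,dh\ll C^\eps\frac{\Delta}{V}.\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and the $J$-invariance of $\phi_0$,
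\begin{align}\label{eq:sob}
|\phi(g)|^2\ll\int_{\Omega_\infty}|\phi_0(gx)|^2\,dx\ll\frac1{\vol(J)}\int_\Omega|\phi_0(gk)|^2\,dk.
\end{align}
So the integral in question is
\[\ll\frac1{\vol(J)}\int_{\bar G(\Q)\backslash\bar G(\A)}|\phi_0(g)|^2\sum_{\gamma\in H(\Q)\backslash\bar G(\Q)}\int_{H_X}\frac{1_\Omega(h^{-1}\gamma g)}{w(h)}\,dh\,dg.\]
Fix $g$ and let $\Gamma$ be the set of cosets $\gamma$ with $\gamma g\in H_X\Omega$. If $\gamma g\in h\Omega$, then $\gamma'\gamma^{-1}h\in H_X\Omega^2$ for all $\gamma'\in\Gamma$, and hence $w(h)\ge\#\Gamma$. For each $\gamma$, the variable $h$ is confined to a translate of $H(\A)\cap\Omega^2$, which has volume $\ll\vol(J\cap H)$. So the sum over $\gamma$ is $\ll\vol(J\cap H)$, and we conclude by \eqref{eq:sizes} and \eqref{eq:L2}.
\end{proof}

We now define two lattices $\Lambda\subset\Lambda^+$ of column vectors and a lattice $\Lambda'$ of row vectors in $\A_f^n$. For $p\nmid C$ all three have local component $\Z_p^n$. For $p\mid M$ we set
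\[\Lambda_p=\Lambda_p^+=\{y\mid v(y_i)\ge a_i\},\qquad\Lambda'_p=\{\eta\mid v(\eta_i)\ge-a_i\},\]
and for $p\mid q$ we set
\[\Lambda_p=q^{-1}\Z_p^n,\qquad\Lambda_p^+=\Lambda_p+q^{-2}\Z_p\,e_n^T,\qquad\Lambda'_p=\Z_p^n.\]
Since $\sum_{j\le n}\lfloor j/2\rfloor=b^2$ and $\sum_{j\le n}\lceil j/2\rceil=b^2+b$, we have
\begin{align}\label{eq:latvol}
\vol(\Lambda)=V,\qquad\vol(\Lambda^+)=qV,\qquad\vol(\Lambda')=\Delta^{-1}.
\end{align}
Let $\Lambda^*$ be the lattice of row vectors dual to $\Lambda^+$. Fix a ball $\cB\subset\R^n$ about $0$ that is sufficiently large in terms of $\Omega_\infty$, and put
\begin{align*}
\cN(h)&=\#\{0\ne y\in\Q^n\mid h^{-1}y\in\cB\times\Lambda\},\\
\cN^*(h)&=\#\{0\ne\eta\in\Q^n\mid\eta h\in\cB\times\Lambda^*\}.
\end{align*}
We write $\Z_q=\prod_{p\mid q}\Z_p$.

\begin{lemma}\label{cusp}
We have
\[\int_{[H_X]}\frac{|\phi(h)|^2}{1+\cN(h)}\,dh\ll C^\eps\frac XV.\]
\end{lemma}

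\begin{proof}
The function $\cN$ is right invariant under $H(\Z_q)$, so we may replace $|\phi(h)|^2$ by the average of $|\phi(hk)|^2$ over $k\in H(\Z_q)$. Regard $\beta$ as an element of $q^{-1}\Z_q^n$. Since $\phi$ is the translate by $u(\beta)$ of a $G(\Z_q)$-invariant function, we have $\phi(hk)=\phi(hu(k\beta-\beta))$. As $k$ varies, $k\beta-\beta$ is equidistributed in a subset of $q^{-1}\Z_q^n$ of density $\prod_{p\mid q}(1-p^{-n})\gg1$. For $p\nmid q$, the function $\phi$ is right invariant under $u(y)$ for all $y\in\ell^{2m}\Lambda_p$. With $\mathcal U=\frac12\cB\times\ell^{2m}\Lambda$ and $\Omega'=u(\cB)\Omega_\infty$, the first inequality in \eqref{eq:sob} thus gives
\[\int_{H(\Z_q)}|\phi(hk)|^2\,dk\ll\frac{C^\eps}V\int_{\Omega'}\int_{\mathcal U}|\phi_0(hu(y)x)|^2\,dy\,dx.\]
Now $hu(y)=u(hy)h$. The map $y\mapsto hy$ from $\mathcal U$ to $\Q^n\backslash\A^n$ scales measures by $|\det h|\asymp X^{-1}$, and its fibres have at most $1+\cN(h)$ elements. So the right hand side is
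\[\ll C^\eps\frac XV(1+\cN(h))\int_{\Omega'}\int_{\Q^n\backslash\A^n}|\phi_0(u(y)hx)|^2\,dy\,dx,\]
and we apply \eqref{eq:mir}.
\end{proof}

It remains to bound $w$. We do this on average over $\Z_q^\times$, viewed as a subgroup of the centre of $H(\A)$ with its probability measure. The exceptional set
\[\mathcal E=\{h\in[H_X]\mid\cN(h)+\cN^*(h)\ge1\}\]
is stable under this group. If $\eta h\in\cB\times\Lambda'$, we let $B(\eta)\in\Z/q\Z$ be the last entry of $\eta h$ modulo $q$.

\begin{lemma}\label{count}
For $h\in[H_X]\setminus\mathcal E$ we have
\[\int_{\Z_q^\times}w(hz)\,dz\ll1+C^\eps\frac VX\sum_{\substack{0\ne\eta\in\Q^n\\ \eta h\in\cB\times\Lambda'}}(B(\eta),q).\]
\end{lemma}

\begin{proof}
Consider a coset counted by $w(h)$. Since $\A^\times=\Q^\times\R_{>0}\widehat\Z^\times$, it has a representative $\gamma\in G(\Q)$ with $\gamma h=\lambda h'k$, where $h'\in H_X$, $k\in\Omega_\infty^2\times J$ and $\lambda>0$ is a scalar at the real place. Determinants show that $\lambda\asymp1$. Write
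\[\gamma^{-1}e_m^T=\begin{pmatrix}y\\c_1/q\end{pmatrix},\qquad e_m\gamma=(\eta,\ c_2/q).\]
The quadruple $(y,\eta,c_1,c_2)$ determines $H(\Q)\gamma$, and $e_m\gamma\gamma^{-1}e_m^T=1$ means that
\begin{align}\label{eq:bil}
c_1c_2=q^2(1-\eta y).
\end{align}
Moreover,
\[\begin{pmatrix}h^{-1}y\\c_1/q\end{pmatrix}=\lambda^{-1}k^{-1}e_m^T,\qquad(\eta h,\ c_2/q)=\lambda e_mk.\]
We read off these identities place by place. At the real place all entries are bounded. For $p\nmid q$ we get $h^{-1}y\in\Lambda_p^+$, $\eta h\in\Lambda_p'$ and $c_1,c_2\in\Z_p$. For $p\mid q$ we have $k\in u(\beta)K_mu(-\beta)$, so that
\[\begin{pmatrix}h^{-1}y-c_1\beta/q\\c_1/q\end{pmatrix}\in q^{-1}\Z_p^m,\qquad(\eta h,\ \eta h\beta+c_2/q)\in\Z_p^m.\]
Altogether,
\begin{align}\label{eq:box}
h^{-1}y\in\tfrac12\cB\times\Lambda^+,\qquad\eta h\in\cB\times\Lambda',\qquad c_1,c_2\in\Z,\qquad c_1,c_2\ll q,
\end{align}
and $c_1\equiv A(y)$, $c_2\equiv-B(\eta)$ modulo $q$. Here $A(y)$ is the last entry of $q^2h^{-1}y$ modulo $q$, and $A(y)=0$ if and only if the finite part of $h^{-1}y$ lies in $\Lambda$.

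Replacing $h$ by $hz$ does not change \eqref{eq:bil} and \eqref{eq:box}, and it turns the congruences into
\begin{align}\label{eq:cong}
c_1\equiv z^{-1}A(y),\qquad c_2\equiv-zB(\eta)\qquad(\operatorname{mod}q).
\end{align}
So $w(hz)$ is at most the number of solutions of \eqref{eq:bil}, \eqref{eq:box} and \eqref{eq:cong}. We use the hypothesis on $h$ in two ways. Since $\cN(h)=0$, a vector $y$ as in \eqref{eq:box} is determined by $A(y)$. Since $\cN^*(h)=0$, the number of these vectors is $\ll qV/X$. The latter follows from Poisson summation for a majorant of $1_\cB$ whose Fourier transform is supported in $\cB$.

If $c_1=0$, then $A(y)=0$ and so $y=0$. This contradicts \eqref{eq:bil}.

If $\eta=0$, then $q\mid c_2$ and $c_1c_2=q^2$. This leaves $\mathcal O(1)$ pairs $(c_1,c_2)$, and for given $z$ each of them determines $y$. These solutions contribute $\mathcal O(1)$.

Finally, fix $y$ and $\eta\ne0$. By \eqref{eq:bil} and the divisor bound there are $\mathcal O(q^\eps)$ pairs $(c_1,c_2)$ with $c_1c_2\ne0$, and they do not depend on $z$. For each pair, the second congruence in \eqref{eq:cong} holds for at most $(B(\eta),q)$ classes $z$ modulo $q$. A solution with $c_2=0$ exists only if $(B(\eta),q)=q$, and then there are $\mathcal O(1)$ values of $c_1$ for each $z$. So the average number of solutions with the given $y$ and $\eta$ is $\ll q^{\eps-1}(B(\eta),q)$. We sum this over $y$ and $\eta$.
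\end{proof}

\section{Proof of Theorems 1 and 2}

We first show that, for $1\le X\le C^{m/2}$,
\begin{align}\label{eq:key}
\left(\int_{[H_X]}|\phi(h)\phi'(h)|\,dh\right)^2\ll C^\eps\left(1+\frac\Delta V\right).
\end{align}

The function $|\phi'|$ is invariant under $\Z_q^\times$, so in its integral against $w$ we may replace $w$ by the average in Lemma \ref{count}. We bound $(B(\eta),q)$ by the sum of all $d\mid q$ with $d\mid B(\eta)$. The condition $d\mid B(\eta)$ defines a sublattice of index $d$ in $\Lambda'$. By \eqref{eq:row}, \eqref{eq:mass} and \eqref{eq:latvol},
\[\int_{[H_X]\setminus\mathcal E}|\phi'(h)|^2w(h)\,dh\ll C^\eps\Big(1+\frac VX\sum_{d\mid q}d\cdot\frac X{d\Delta}\Big)\ll C^\eps\left(1+\frac V\Delta\right).\]
By Cauchy--Schwarz and Lemma \ref{bulk}, the contribution of $[H_X]\setminus\mathcal E$ satisfies \eqref{eq:key}.

On $\mathcal E$ we have $1+\cN\le2\cN+\cN^*$. By \eqref{eq:row}, \eqref{eq:col} and \eqref{eq:latvol},
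\[\int_{\mathcal E}|\phi'(h)|^2(1+\cN(h))\,dh\ll C^\eps\left(\frac VX+\frac X{qV}\right).\]
Cauchy--Schwarz and Lemma \ref{cusp} now give
\[\left(\int_{\mathcal E}|\phi(h)\phi'(h)|\,dh\right)^2\ll C^\eps\left(1+\frac{X^2}{qV^2}\right).\]
Since $X^2\le C^m=qV\Delta$ by \eqref{eq:VD}, this completes the proof of \eqref{eq:key}.

Next we pass from the period to the $L$-function. Let $\rho$ be a smooth function on $\R_{>0}$ with $\rho(x)=0$ for $x\le1/2$ and $\rho(x)+\rho(1/x)=1$. Its Mellin transform $\widehat\rho(s)=\int_0^\infty\rho(x)x^{-s-1}dx$ continues to an odd meromorphic function that decays rapidly in vertical strips. Its only pole is a simple one at $0$ with residue $1$. Put
\[S(X)=\int_{\mathfrak a}\vartheta(\mu)\,\frac1{2\pi i}\int_{(2)}\cZ_\mu(1/2+s)X^s\widehat\rho(s)\,ds\,d\mu.\]
For $X\le1$ we have trivially $S(X)\ll\ell^{\mathcal O(1)}\ll C^\eps$. By \eqref{eq:period} and Mellin inversion,
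\[\kappa S(X)=\int_{H(\Q)\backslash H(\A)}\phi(h)\phi'(h)\rho(X|\det h|)\,dh.\]
The weight in $S(X)-S(X/2)$ is bounded and supported on $H_X$. So \eqref{eq:key} and \eqref{eq:sizes} give $|S(X)-S(X/2)|^2\ll C^\eps(V+\Delta)$ for $1\le X\le C^{m/2}$. Summing dyadically, we obtain
\begin{align}\label{eq:S}
|S(C^{m/2})|^2\ll C^\eps(V+\Delta).
\end{align}

Put $\wt\mu=(-\mu_m,\dots,-\mu_1)$. Applying the automorphism $g\mapsto w_mg^\iota w_m$ to the Jacquet integral shows that $\wt W^\circ_{\mu,\infty}$ is the function $W^\circ_{\wt\mu,\infty}$ formed with $\bar\psi$. Let $\wt\cZ$ and $\wt S$ be defined like $\cZ$ and $S$, but with the data $\wt\pi$, $\bar\psi$, $f(x^\iota)$, $\wt W'_\infty$ and $\vartheta(\wt\mu)$. The representation $\wt\pi$ satisfies the same hypotheses as $\pi$, so \eqref{eq:S} also holds for $\wt S$. The functional equation of $L(s,\pi)$ and the archimedean local functional equation \cite{Ja} show that
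\[\cZ_\mu(s)=\varepsilon\,C^{m(1/2-s)}\wt\cZ_{\wt\mu}(1-s),\qquad|\varepsilon|=1.\]
The number $\varepsilon$ does not depend on $\mu$ because $\sum_j\mu_j=0$. The function $\cZ_\mu$ is entire, since the archimedean integral is an entire multiple of the gamma factor of $\prod_jL(s+\mu_j,\pi)$, and it grows at most polynomially in vertical strips. Shifting the contour in $S(C^{m/2})$ to $\Re s=-2$ therefore gives
\begin{align}\label{eq:afe}
\int_{\mathfrak a}\vartheta(\mu)\cZ_\mu(1/2)\,d\mu=S(C^{m/2})+\varepsilon\wt S(C^{m/2})\ll C^\eps(V+\Delta)^{1/2}.
\end{align}

The function $\mu\mapsto\cZ_\mu(1/2)$ is holomorphic and $\ll C^{m}$ on a fixed complex neighbourhood of $0$. By Taylor expansion and the choice of $\vartheta$, the left hand side of \eqref{eq:afe} equals $\cZ_0(1/2)+\mathcal O(C^{m}Y^{-D})$. The error is $\mathcal O(1)$ if $D$ is large in terms of $n$ and $\eps$. By \eqref{eq:arch} and the bound for the exponents of $\pi_\ell$, we have $|\cZ_0(1/2)|\gg|L(1/2,\pi)|^m$. Hence
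\[|L(1/2,\pi)|^{2m}\ll C^\eps(V+\Delta),\]
which is Theorem \ref{thm2}.

To prove Theorem \ref{thm1}, let $\pi_0$ be the transfer of $\pi_F$ to $\GL_4(\A)$. It is cuspidal, and at each place its Langlands parameter is that of $\pi_F$, see \cite{GT,Sc}. In particular, $L(s,\pi_0)=L(s,F)$, and the weight $k$ leaves only finitely many possibilities for $\pi_{0,\infty}$. For $p\mid N$, the representation $\pi_{F,p}$ has a vector fixed by the Siegel parahoric subgroup, and $\pi_{0,p}$ is generic. By \cite[Tables A.7 and A.15]{RS}, $\pi_{F,p}$ is of type I, IIa, IIIa, VIa or VIb. For the first two types $\pi_{0,p}$ has conductor $1$ and $p$, respectively. For the other three it has conductor $p^2$ and is of the form \eqref{eq:type} with $b=2$.

We apply Theorem \ref{thm2} to $\pi=\pi_0\otimes\chi|\cdot|^{it}$. Let $M$ be the product of those $p\mid N_1$ at which one of the last three types occurs. Then $q=C/M^2\le(N_1/M)N_2^2r^4$, and therefore
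\[|L(1/2+it,F\times\chi)|^{10}\ll(Nr)^\eps(M^4q^4+M^6)\le(Nr)^\eps(N_1^4N_2^8r^{16}+N_1^6).\]
This is \eqref{eq:main}. For $r=1$ the bound reads $N^\eps((N/N_2)^{3/5}+(NN_2)^{2/5})$, which gives \eqref{eq:sub}. Under the hypothesis of Corollary \ref{kor1}, $N$ has a divisor $N_2$ in $[N^{1/5-2\delta/5},N^{1/5+3\delta/5}]$, and that corollary follows. Corollary \ref{kor2} is the case $N_1=N$ of \eqref{eq:main}.

\end{document}
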